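# Limit shapes for RSK in arbitrary domains and for Demazure measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit shape of the RSK partition of an array of independent geometric variables whose means have an arbitrary macroscopic profile. It is given by a concave variational problem with an explicit algebraic surface tension. This covers the Young diagram models of Azenhas, Gobet and Lecouvey and proves the convergence predicted for them by Betea, Nazarov and Nikitin. In the Poisson limit it proves Sjöstrand's triangular limit shape conjecture. We also solve the variational problem on the homogeneous staircase. This gives an explicit law of large numbers for the Demazure measure on compositions, including the order of the parts.

## 1. Introduction

Let $W=(W(i,j))_{1\le i,j\le n}$ be an array of nonnegative integers, with $i$ the horizontal coordinate. Row $j$ gives the word $w_j=1^{W(1,j)}\cdots n^{W(n,j)}$, and the *word of $W$* is $w_1\cdots w_n$. Each letter thus sits at a site $(i,j)$.

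A *chain* in a word is a weakly increasing subsequence. An *antichain* is a strictly decreasing one. If $\lambda$ is the RSK shape of the word, Greene's theorem [Gr] says that

$$G(k)=\lambda_1+\dots+\lambda_k,\qquad F(s)=\sum_i\min(\lambda_i,s)$$

are the largest sizes of a union of $k$ chains and of $s$ antichains, respectively. In particular $\lambda_1$ is the last passage time.

Azenhas, Gobet and Lecouvey [AGL] took independent geometric entries with parameters $x_iy_j$ inside a Young diagram and zeros outside. They expressed the law of $\lambda_1$ through Demazure characters $\kappa_\mu$ and opposite atoms $\bar\kappa^\mu$. For the staircase, $\lambda$ is the decreasing rearrangement of a composition $\mu\in\mathbb Z_{\ge0}^n$ drawn from the *Demazure measure*

$$\mathbb P(\mu)=\bar\kappa^\mu(x)\,\kappa_\mu(y)\prod_{j\le i}(1-x_iy_j).\tag{1}$$

### Previous results

- For a rectangle with product parameters, $\lambda$ follows a Schur measure, whose asymptotics are classical [Jo, Ok]. For the staircase with $x=y$, the law of $\lambda$ also reduces to Schur functions [BR]. That reduction forgets the order of the parts of $\mu$.
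- The Cauchy identities of [AGL] have been extended to all Young diagrams [FKM, KM] and to skew diagrams [Pe]. These are exact results at finite size.
- Betea, Nazarov and Nikitin [BNN] obtained GOE Tracy–Widom fluctuations for $\max_i\mu_i$ with constant parameters. They list the global asymptotics of Demazure measures as open. They report numerical evidence for a limit shape of $\lambda$, and expect one for general diagrams.
- For random points in the plane with an arbitrary density, Sjöstrand [Sj] proved a variational principle involving an undetermined function $\Phi$. He conjectured a formula for $\Phi$ from simulations [Sj, Conjecture 3.5].

### Results

A geometric variable of mean $m\ge0$ equals $t$ with probability $(1-q)q^t$, where $q=m/(1+m)$. Let $W_n$ have independent geometric entries with means $m_n(i,j)$. We assume:

**(H)** The means are uniformly bounded. There is a function $m$ such that, for almost every $z\in[0,1]^2$, we have $m_n(i_n,j_n)\to m(z)$ whenever $(i_n,j_n)/n\to z$.

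No product structure is required, and the arrays for different $n$ may be coupled in any way.

For $a,b,m>0$, define $A,B,C>0$ by $\coth A=2a+1$, $\coth B=2b+1$ and $\coth C=2m+1$. If $A,B,C$ satisfy the triangle inequalities, put

$$\sigma(a,b,m)=2\sqrt{abm(1+a)(1+b)(1+m)}-ab-am-bm-2abm.\tag{2}$$

For all other $a,b,m\ge0$, put $\sigma(a,b,m)=\min(a,b,m)$.

Let $\mathcal H_p$ be the set of functions $[0,1]^2\to[0,p]$ that are nondecreasing in each variable. Such functions are measurable and differentiable almost everywhere [CC]. Derivatives below are pointwise.

**Theorem 1.** *Assume (H). Almost surely, for every $p\ge0$,*

$$\frac1{n^2}\sum_i\min(\lambda_i,pn)\longrightarrow \mathcal F(p):=\max_{h\in\mathcal H_p}\iint\sigma(h_x,h_y,m)\,dx\,dy .$$

*Consequently $\frac1n\sum_{i\le n}\delta_{\lambda_i/n}$ converges weakly to the probability measure that gives mass $\mathcal F'(p+)$ to $(p,\infty)$.*

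For example, take parameters $X(i/n)Y(j/n)$ on Young or skew diagrams whose rescaled boundaries converge to that of a region $\Lambda$. Suppose $X,Y\ge0$ are continuous and $\max X\cdot\max Y<1$. Then (H) holds with $m=\mathbf 1_\Lambda XY/(1-XY)$. This gives the limit shapes expected in [BNN], including the case $x\ne y$ emphasized in [AGL].

**Theorem 2 (Sjöstrand's conjecture).** *Take a homogeneous Poisson process with $\gamma$ expected points on a square whose sides have slopes $\pm1$. Let $\Lambda_\gamma(p)$ be the largest size of a union of $\lfloor p\sqrt\gamma\rfloor$ decreasing subsets. For $0\le p\le\sqrt2$,*

$$\Lambda_\gamma(p)/\gamma\longrightarrow\sqrt2\,p-p^2/2\quad\text{in probability as }\gamma\to\infty.$$

*So the Robinson–Schensted limit shape is an isosceles right triangle.*

Sjöstrand showed that this limit shape is $\Phi'$ [Sj, §3]. His variational principle therefore becomes explicit. For a Poisson process of intensity $\gamma\varphi$, with $\varphi$ integrable on an open set of finite area, the corresponding limit is

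$$\max_h\iint\Big[\varphi-\big(\sqrt\varphi-\sqrt{h_xh_y}\big)_+^2\Big],$$

where $h$ ranges over functions with values in $[0,p]$ that are nondecreasing for the product order.

The last theorem describes $\mu$ itself. Fix $r\in(0,1)$ and put $\alpha=4r/(1-r)^2$. Define

$$S(\xi)=\frac2\pi\int_{-1}^\xi\sqrt{1-t^2}\,dt,\qquad 
p(\omega)=\frac2\pi\int_0^\omega\Big[\sqrt{1-t^2+\alpha(\omega^2-t^2)}-\sqrt{1-t^2}\Big]dt .$$

Let $\xi$ have the semicircle distribution function $S$. Let $\zeta\in[0,1]$ have the conditional law

$$\mathbb P(\zeta\le\omega\mid\xi)=\min\left\{1,\sqrt{\frac{1+\alpha\omega^2/(1-\xi^2)}{1+\alpha}}\right\},\qquad 0\le\omega\le1.\tag{3}$$

**Theorem 3.** *Let $\mu$ have law (1) with all $x_i=y_j=r$. Then $\frac1n\sum_i\delta_{(i/n,\,\mu_i/n)}$ converges weakly, in probability, to the law of $(S(\xi),p(\zeta))$.*

As $r\to1$, the pair $(\xi,\zeta)$ becomes uniform on the upper half of the unit disc, and $(1-r)p(\omega)\to\omega^2$.

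We determine the order of the parts only for constant parameters, and we do not study fluctuations.

### Method

The main step is a sharp bound on chains and antichains in a box. We obtain it by passing a uniformly random rectangular tableau through the rows of $W$. Greene's theorem then turns the two local upper bounds into a global equality, so no lower-bound construction is needed.

The tableau move is the combinatorial $R$-matrix [Sh]. Stationary tableaux of this kind appear in randomized box-ball systems [KLO]. Their use here was suggested by the links between affine crystals and paths on a cylinder in [LPS, Fr, IMS]. Encoding antichains by a monotone function follows [Sj].

## 2. The surface tension

For $a,m\ge0$ and $0\le v\le1$, let

$$E(a,v,m)=\tfrac12\Big[a+v+m-\sqrt{(a+v+m)^2-4am(1-v)}\Big].$$

This continuous function is the root in $[0,\min(a,m)]$ of

$$(a-E)(m-E)=v(E+am).\tag{4}$$

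**Lemma 4.** *We have $\sigma(a,b,m)=\min_{0\le v\le1}[E(a,v,m)+bv]$. The function $\sigma$ is continuous, concave in $(a,b)$, and differentiable where $a,b,m>0$.*

*Proof.* If $abm=0$, both sides vanish. Otherwise put $z=E+am$. As $v$ runs from $1$ to $0$, the variable $z$ runs from $am$ to $am+\min(a,m)$. By (4),

$$E+bv=(1+b)z+\frac{abm(1+a)(1+m)}z-ab-am-bm-2abm .$$

The minimum over all $z>0$ is (2), attained at $z_*^2=abm(1+a)(1+m)/(1+b)$.

The conditions $z_*\ge am$, $z_*\le a(1+m)$ and $z_*\le m(1+a)$ read $B\le A+C$, $A\le B+C$ and $C\le A+B$. If one fails, the constrained minimum is at an endpoint and equals $b$, $a$ or $m$, respectively. In each case this is $\min(a,b,m)$. This proves the formula and continuity.

The radicand in $E$ is $a^2+2a(v-m+2mv)+(v+m)^2$, and $|v-m+2mv|\le v+m$. Its square root is therefore convex in $a$. So $\sigma$ is a minimum of concave functions of $(a,b)$.

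Finally, (2) equals

$$m-\Big(\sqrt{m(1+a)(1+b)}-\sqrt{(1+m)ab}\Big)^2,$$

and the bracket vanishes when $C=A+B$. So the two formulas for $\sigma$ agree to first order there. The other two boundaries follow by symmetry in $a,b,m$. ∎

For $u\ge0$ and $0\le v\le1$, define

$$\tau(u,v,m)=\inf_{a\ge0}\,[m-E(a,v,m)+au].$$

Lemma 4 gives

$$\sigma(a,b,m)+\tau(u,v,m)\le m+au+bv.\tag{5}$$

## 3. A local bound

### Greene invariants with thresholds

Let $w$ be a word and $J=\{J_1,\dots,J_\ell\}$ a multiset of thresholds. Let $f_w(J)$ be the largest total size of $\ell$ disjoint, possibly empty, chains such that the $l$-th uses only letters $\le J_l$.

Define $f^*_w(J)$ in the same way using chains with letters $\ge J_l$. Define $\bar f_w(J)$ using antichains with letters $\ge J_l$.

**Lemma 5.**

*(a) The functions $f_w,f^*_w,\bar f_w$ depend only on the Knuth class of $w$.*

*(b) For any words $w',w$,*

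$$f_{w'w}(J)-f_w(J)\le G_{w'w}(k)-G_w(k)\quad\text{if }|J|\le k,$$

$$\bar f_{w'w}(J)-\bar f_w(J)\le F_{w'w}(s)-F_w(s)\quad\text{if }|J|\le s.$$

*Proof.* Standardize by numbering equal letters from left to right, and adjust the thresholds. This preserves chains, antichains and Knuth equivalence. On words with distinct letters, reversal and complementation also preserve Knuth equivalence. It therefore suffices to treat $f$, for distinct letters.

(a) We follow Greene's argument. The Knuth moves are $xzy\leftrightarrow zxy$ and $yxz\leftrightarrow yzx$, with $x<y<z$. A family of chains survives a move unless $xz$ becomes $zx$ and some member has the form $C_1xzC_2$.

If $y$ is unused, replace $z$ by $y$ in the first move, and $x$ by $y$ in the second. If $y$ lies in a member $D_1yD_2$, replace the two members as follows:

- in the first move, by $D_1zC_2$ and $C_1xyD_2$;
- in the second move, by $D_1yzC_2$ and $C_1xD_2$.

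The total size is unchanged and no last letter increases.

(b) Pad $J$ with $-\infty$ so that $|J|=k$, and sort it. Encode a chain by the nondecreasing function whose value at position $t$ is its last letter so far, or $-\infty$ if there is none. Conversely, any nondecreasing function *covers* the positions where it equals the letter, and these positions form a chain.

Let $X_1,\dots,X_k$ encode an optimizer for $f_{w'w}(J)$. Let $Y_1,\dots,Y_k$ encode one for $G_w(k)$, extended by $-\infty$ on $w'$. Sort each family pointwise. This preserves monotonicity, the covered set, and the bounds $X_l\le J_l$.

The family $\min(X_l,Y_l)$ covers at most $f_w(J)$ positions. The family $\max(X_l,Y_l)$ covers at most $G_{w'w}(k)$. A position covered by an old family is covered by at least one new family.

A position covered by both old families is covered by both new ones. Indeed, suppose its letter equals $X_l(t)=Y_{l'}(t)$, say with $l\le l'$. Then it equals both $\max(X_l,Y_l)(t)$ and $\min(X_{l'},Y_{l'})(t)$. Counting covered positions proves (b). ∎

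### Passing a rectangle through the array

Fix $1\le k<N$ and $s\ge1$. Let $\mathcal T$ be the set of semistandard tableaux of shape $(s^k)$ on $\{1,\dots,N\}$, identified with their reading words. Let $\mathcal R$ be the set of weakly increasing words on this alphabet. Write $P(\cdot)$ for the insertion tableau.

The plactic Pieri rule, in its row and column insertion forms [Fu, §1.1 and §A.2], says that

$$(T,w)\mapsto P(Tw),\qquad (T',w')\mapsto P(w'T')$$

are both bijections from $\mathcal T\times\mathcal R$ onto the tableaux whose shape is $(s^k)$ plus a horizontal strip. These shapes are

$$(s+c,\,s^{k-1},\,e),\qquad c\ge0,\quad 0\le e\le s.\tag{6}$$

Thus the Knuth equivalence $Tw\equiv w'T'$ defines a bijection $(T,w)\mapsto(T',w')$ of $\mathcal T\times\mathcal R$, with $|w|=|w'|=c+e$.

Consider an array with $N$ columns and rows $w_1,\dots,w_M$. Given $T_0\in\mathcal T$, define $T_j$ by $T_{j-1}w_j\equiv w_j'T_j$. Let $c_j,e_j$ be the corresponding numbers in (6).

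Call a chain or antichain *active* in every row from that of its first letter to that of its last.

**Lemma 6.** *Any $L$ disjoint chains, at most $k$ of which are active in each row, have total size at most $\sum_jc_j+sL$. Any $L$ disjoint antichains, at most $s$ of which are active in each row, have total size at most $\sum_je_j+kL$.*

*Proof.* Let $n_j$ be the number of letters that the chains use in row $j$. For each chain active in row $j$, record its last letter in rows $\le j$. Call this multiset $\tilde J^j$. Delete the entries of the $L_j$ chains that end in row $j$ to obtain $J^j$. Thus $J^M=\emptyset$, and we set $J^0=\emptyset$.

Appending the letters used in row $j$ to an optimizer in $T_{j-1}$ gives

$$f_{T_{j-1}}(J^{j-1})+n_j\le f_{T_{j-1}w_j}(\tilde J^j).$$

By (6), we have $G_{w_j'T_j}(k)-G_{T_j}(k)=c_j$. So Lemma 5 bounds the right side by $f_{T_j}(\tilde J^j)+c_j$. A chain in $T_j$ has at most $s$ letters, so

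$$f_{T_{j-1}}(J^{j-1})+n_j\le f_{T_j}(J^j)+c_j+sL_j .$$

Summing over $j$ proves the first claim.

For the second, use $\bar f$ in the same way. Here $F_{w_j'T_j}(s)-F_{T_j}(s)=e_j$, and an antichain in $T_j$ has at most $k$ letters. ∎

**Proposition 7.** *Fix $a,m,\varepsilon>0$ and $v\in(0,1)$, and write $E=E(a,v,m)$. There is a constant $K$ with the following property. Let an array with $N$ columns and $M$ rows have independent geometric entries of mean at most $m$. With probability at least $1-KM\exp(-N/K)$, both statements below hold for every $L$.*

1. *Any $L$ disjoint antichains, at most $aN$ of which are active in each row, have total size at most $(E+\varepsilon)MN+vNL$.*
2. *Any $L$ disjoint chains, at most $vN$ of which are active in each row, have total size at most $(m-E+\varepsilon)MN+aNL$.*

*Proof.* By monotone coupling we may assume that all means equal $m$. We may also assume that $N$ is large. Take $s=\lfloor aN\rfloor$ and $k=\lfloor vN\rfloor$. Choose $T_0$ uniformly in $\mathcal T$, independently of the array.

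A row $w$ has probability proportional to $q^{|w|}$, and our bijection preserves $|w|$. By induction, each $T_j$ is uniform and independent of the later rows.

Hence $\pi(c,e)=\mathbb P(c_j=c,\,e_j=e)$ is proportional to $q^{c+e}$ times the number of tableaux of shape (6). Weyl's dimension formula gives

$$\pi(c,e)\propto q^{c+e}(s+c-e+k)\prod_{i=1}^{k-1}(c+i)(s-e+i)\prod_{i=1}^{N-k-1}(s+c+k+i)(e+i).$$

For $0\le e<s$, it follows that

$$\frac{\pi(c,e+1)}{\pi(c,e)}=q\cdot\frac{s+c-e+k-1}{s+c-e+k}\cdot\frac{s-e}{s-e+k-1}\cdot\frac{e+N-k}{e+1}.$$

This ratio decreases in $e$. When $e/N\to t\in(0,a)$, it converges uniformly in $c$ to

$$\frac{q(a-t)(t+1-v)}{(a-t+v)\,t}.$$

The limit is strictly decreasing in $t$, and by (4) it equals $1$ at $t=E\in(0,a)$.

So for small $\varepsilon$, the ratio is bounded away from $1$ on each side outside $|e/N-E|\le\varepsilon/4$. Summing geometric series shows that $|e_j/N-E|>\varepsilon/2$ has probability exponentially small in $N$.

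The same holds for $|(c_j+e_j)/N-m|>\varepsilon/2$, because $c_j+e_j$ is the row sum. A union bound over the rows and Lemma 6 finish the proof. ∎

## 4. Proof of Theorem 1

We work on an event of probability one on which two things hold.

First, $n^{-2}\sum W_n(i,j)\delta_{(i,j)/n}\to m\,dx\,dy$ weakly. This follows from (H) and Borel–Cantelli, since the mass of a rectangle has variance $O(n^{-2})$.

Second, the conclusions of Proposition 7 hold in $nR$ for all large $n$. We require this for every rational rectangle $R$ and all rational parameters such that the means in $nR$ are eventually at most the mean parameter. This also follows from Borel–Cantelli.

Fix $p\ge0$. Put $s_n=\lfloor pn\rfloor$ and $k_n=\#\{i:\lambda_i>s_n\}\le n$. Then

$$F(s_n)+G(k_n)=|\lambda|+s_nk_n.\tag{7}$$

**Step 1: a height function for antichains.** Choose a largest union of $s_n$ antichains. Label each chosen letter by the length of the longest chain of chosen letters ending at it. The labels are at most $s_n$, and letters with equal labels form an antichain.

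Let $h_n(i,j)$ be the largest label in $[1,i]\times[1,j]$, or $0$ if there is none. A label at $(i,j)$ lies in $(h_n(i-1,j),\,h_n(i,j)]$.

Restrict these antichains to a box $(i_0,i_1]\times(j_0,j_1]$. At most $h_n(i_1,j_1)-h_n(i_0,j_0)$ of them are nonempty. At most $h_n(i_1,j)-h_n(i_0,j)$ are active in row $j$.

**Step 2: a height function for chains.** Choose $k_n$ disjoint chains of total size $G(k_n)$. Extend them to bi-infinite up-right lattice paths, with zero weights outside the square. Let $X_1(t)\le\dots\le X_{k_n}(t)$ be their sorted first coordinates on the line $i+j=t$. Put

$$Y_l(t)=\max_{l'\le l}\,\big(X_{l'}(t)+l-l'\big).\tag{8}$$

The $Y_l$ have increments in $\{0,1\}$ and are strictly ordered. They cover every site of the old paths: if $l'$ attains the maximum in (8), then $Y_{l'},\dots,Y_l$ fill the interval $[X_{l'},Y_l]$, which contains $X_l$. So they are disjoint paths of total weight $G(k_n)$.

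Let $g_n(i,j)=\#\{l:Y_l(i+j)\le i\}$. This function is nondecreasing in $i$ and nonincreasing in $j$. Also $g_n(i,j)-g_n(i-1,j+1)\le1$, so it is $1$-Lipschitz in each variable. It equals $l$ on the $l$-th path.

Hence at most $g_n(i_1,j_0)-g_n(i_0,j_1)+1$ paths meet the box above. At most $g_n(i_1,j)-g_n(i_0,j)+1$ of the resulting chains are active in row $j$.

**Step 3: compactness.** From any subsequence, extract a further one along which:

- $k_n/n\to\rho$;
- $g_n(\lfloor nz\rfloor)/n$ converges uniformly to a Lipschitz function $g$ with values in $[0,\rho]$;
- $h_n(\lfloor nz\rfloor)/n$ converges at every rational $z$;
- the two measures that put mass $n^{-2}$ at the rescaled site of each chosen letter, in Steps 1 and 2 respectively, converge weakly.

Let $h\in\mathcal H_p$ be the pointwise upper limit of $h_n(\lfloor nz\rfloor)/n$. Put $u=-g_y$ and $v=g_x$, both in $[0,1]$. The two limit measures are dominated by $m\,dx\,dy$. Call their densities $\beta$ and $\beta'$. By (7),

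$$\iint\beta+\iint\beta'=\iint m+p\rho.\tag{9}$$

**Step 4: pointwise bounds.** We use the blow-up method [FM] to show that almost everywhere

$$\beta\le\sigma(h_x,h_y,m),\qquad\beta'\le\tau(u,v,m).\tag{10}$$

Let $z$ be an interior Lebesgue point of $\beta$ and $\beta'$ at which (H) holds and $h,g$ are differentiable. Write $\nabla h(z)=(a,b)$. Fix rationals $a'>a$, $m'>m(z)$, $v'\in(0,1)$ and $\theta>0$.

Let $R\ni z$ be a rational rectangle of width $\theta\delta$ and height $\delta$. Then $nR$ has $N\sim\theta\delta n$ columns and $M\sim\delta n$ rows. For small $\delta$ and large $n$, its means are at most $m'$.

Compare $h_n(\lfloor n\,\cdot\rfloor)/n$ with the affine approximation of $h$ at $z$. The upper limit in $n$ of their uniform distance on $R$ is $o(\delta)$ as $\delta\to0$. This follows from differentiability, convergence on a fine rational grid, and monotonicity.

By Step 1, for small $\delta$ and large $n$, at most $a'N$ antichains are active in each row of $nR$. Their total number is at most $(b+a\theta+o(1))M$. Proposition 7 gives

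$$\frac1{|R|}\iint_R\beta\le E(a',v',m')+v'(b+a\theta+o(1)).$$

Let $\delta\to0$, and then $\theta\to0$, $a'\downarrow a$, $m'\downarrow m(z)$. Minimizing over $v'$ gives the first bound in (10), by Lemma 4.

If $v(z)<1$, take rationals $v'\in(v(z),1)$ and $a'>0$. Step 2 and the same argument give

$$\beta'(z)\le m'-E(a',v',m')+a'\big(u(z)+\theta v(z)\big).$$

Let $\theta\to0$, $v'\downarrow v(z)$, $m'\downarrow m(z)$, and minimize over $a'$. Where $v=1$ we have $\tau=m\ge\beta'$. This proves (10).

**Step 5: duality.** Let $\Omega$ be the unit square or its lower triangle $x+y\le1$. Let $g$ be any Lipschitz function on $\Omega$ with $u=-g_y\ge0$ and $v=g_x\ge0$. For every $\tilde h\in\mathcal H_p$,

$$\iint_\Omega(u\tilde h_x+v\tilde h_y)\le p\,\big(g(1,0)-g(0,1)\big).\tag{11}$$

For smooth functions, the left side is $-\oint\tilde h\,dg$, taken counterclockwise. We have $dg\ge0$ on the left and bottom sides, and $dg\le0$ on the rest of the boundary. This gives (11).

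In general, mollify both functions and work on a slightly smaller copy of $\Omega$. The mollified gradients converge at every point of differentiability, so Fatou's lemma gives (11).

Return to the limit $g$ of Step 3. Combining (5), (11), (9) and (10), every $\tilde h\in\mathcal H_p$ satisfies

$$\iint\sigma(\nabla\tilde h,m)+\iint\tau\;\le\;\iint m+p\rho\;\le\;\iint\beta+\iint\tau.\tag{12}$$

Therefore

$$\iint\sigma(\nabla\tilde h,m)\le\iint\beta\le\iint\sigma(\nabla h,m).$$

So $h$ is a maximizer, and $F(s_n)/n^2\to\iint\beta=\mathcal F(p)$. The limit does not depend on the subsequence.

The functions $p\mapsto n^{-2}\sum_i\min(\lambda_i,pn)$ are concave, with right derivatives $n^{-1}\#\{i:\lambda_i>pn\}$. These derivatives converge wherever $\mathcal F$ is differentiable. Tightness follows from $|\lambda|=O(n^2)$. This proves Theorem 1. ∎

If $\tilde h$ is any maximizer, then (12) is an equality. So (5) is an equality almost everywhere at $(a,b)=\nabla\tilde h$. Since (5) holds for all $(a,b)$, we obtain the following.

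**Corollary 8.** *Let $g$ be any subsequential limit from Step 3, for any choice of optimal chains. Let $\tilde h$ be any maximizer. Almost everywhere, $(-g_y,g_x)$ is a supergradient of $\sigma(\cdot,\cdot,m)$ at $\nabla\tilde h$.*

## 5. Proof of Theorem 2

Use the region $D=\{|x-\frac12|+|y-\frac12|<\frac12\}$, with intensity $2\gamma$. Fix $0<p<\sqrt2$ and a large $K$. Divide the unit square into $n^2$ cells, where $n=\lceil K\sqrt\gamma\rceil$.

The numbers of points in the cells contained in $D$ are independent Poisson variables with mean $2/K^2+o(1)$. Couple each with a geometric variable of mean $2/K^2$, with expected absolute difference $O(K^{-4})+o(1)$. Put zero in all other cells. The total expected difference between the two arrays is $(O(K^{-2})+o(1))\gamma$.

Antichains of the Poisson array give decreasing subsets of points. Adding or deleting one letter changes $F$ by at most one.

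Apply Theorem 1 to the geometric array, with the test function equal to $(p/K)(x+y-\frac12)$ on $D$. It gives

$$\liminf_{\gamma\to\infty}\frac{F(\lfloor p\sqrt\gamma\rfloor)}\gamma\ \ge\ \frac{K^2}2\,\sigma\Big(\frac pK,\frac pK,\frac2{K^2}\Big).$$

Since $p^2<2$, formula (2) applies for large $K$. The right side tends to $\phi(p):=\sqrt2p-p^2/2$ as $K\to\infty$. By Markov's inequality, for every $\varepsilon>0$ we have $\Lambda_\gamma(p)\ge(\phi(p)-\varepsilon)\gamma$ with probability tending to one.

Put $p'=\sqrt2-p$. By reflection symmetry, the same lower bound with $p'$ in place of $p$ holds for the largest union of $\lfloor p'\sqrt\gamma\rfloor$ increasing subsets.

An increasing set and a decreasing set share at most one point. So the sizes of the two unions add up to at most $(1+pp'+o(1))\gamma$. Since $\phi(p)+\phi(p')=1+pp'$, both lower bounds are sharp.

The endpoint values follow by monotonicity. Concavity gives the limit profile $(\sqrt2-p)_+$ for the rescaled column lengths. ∎

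## 6. Proof of Theorem 3

### The composition records endpoints of optimal chains

Let $W(i,j)$ be independent geometric variables of parameter $r^2$ for $i+j\le n+1$, and zero otherwise. Then (H) holds with $m=r^2/(1-r^2)$ on the triangle $\Omega=\{x+y\le1\}$, and $m=0$ elsewhere.

Let $w$ be the word of $W$ read backwards, with each letter $i$ replaced by $n+1-i$. It has the same chains as $W$, traversed backwards. The tableau $P(w)$ is the insertion tableau that [AGL] attach to the lower triangular matrix $(W(n+1-i,j))_{i,j}$.

We use two known facts about the left key of $P(w)$.

- Its weight $\mu$ has law (1). This is Lascoux's theorem [La], in the form given in [AGL, §2.5]. Its columns are the sets $\{i:\mu_i>s\}$.
- Suppose $k$ is a column length of $\lambda$. Then $w$ is Knuth equivalent to a product $D_1D_2\cdots$ of strictly decreasing words whose lengths permute the column lengths of $\lambda$, with $|D_1|=k$. The letters of $D_1$ form the key's column of length $k$ [LS; Fu, §A.5].

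**Lemma 9.** *Let $I=\{i:\mu_i>s\}$ and $k=|I|$. There are $k$ disjoint chains in $w$, of total size $G(k)$, whose first letters are the elements of $I$.*

*Proof.* Assume $k>0$. Since $G(k)=\sum_j\min(k,|D_j|)$, every optimal family in $D_1D_2\cdots$ uses all of $D_1$. Its first letters are therefore $I$.

By Lemma 5(a), for $|J|=k$ we conclude that $f_w^*(J)=G(k)$ if and only if $J\le I$, comparing the sorted lists entry by entry.

Taking $J=I$ gives an optimal family in $w$ whose first letters satisfy $J'\ge I$. None of its chains is empty, because $\lambda_k>0$. This family also shows that $f^*_w(J')=G(k)$, so $J'\le I$. ∎

In $W$, these chains end in the distinct columns $n+1-i$, for $i\in I$. Extend them vertically to the line $i+j=n+1$, and use them in Step 2 of Section 4. Operation (8) does not move distinct positions on that line. Hence

$$g_n(i,n+1-i)=\#\{i'\le i:\ \mu_{n+1-i'}>pn\}.\tag{13}$$

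It remains to find the limit of $g_n$ along the antidiagonal. We do this by constructing a maximizer. For the Poisson problem on a square, Sjöstrand [Sj] found an explicit maximizer assuming his conjecture.

### A complex parameter for the slopes

For $Z\ne0$ with $\operatorname{Im}Z\ge0$, put $U=|1+rZ|$ and $V=|Z+r|$. Define $a,b,u,v$ by

$$\begin{aligned}
2a+1&=\frac{U+rV}{1-r^2},&\qquad 2b+1&=\frac{V+rU}{(1-r^2)|Z|},\\
1-2v&=\frac{U-rV}{1-r^2},&\qquad 1-2u&=\frac{V-rU}{(1-r^2)|Z|}.
\end{aligned}\tag{14}$$

Apply the triangle inequality to the identities

$$(1+rZ)-r(Z+r)=1-r^2,\qquad (Z+r)-r(1+rZ)=(1-r^2)Z.$$

It gives $a,b\ge0$ and $u,v\in[0,1]$. Its equality cases show that:

- $a=b=0$ for $Z\in[-1/r,-r]$, and $a,b>0$ otherwise;
- $u=0$ for real $Z>0$ and for $Z\le-1/r$;
- $v=0$ for real $Z>0$ and for $-r\le Z<0$.

**Lemma 10.** *The vector $(u,v)$ is a supergradient of $\sigma(\cdot,\cdot,m)$ at $(a,b)$.*

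*Proof.* By continuity we may assume $\operatorname{Im}Z>0$. We have

$$U^2=1+r^2|Z|^2+2r\operatorname{Re}Z,\qquad V^2=r^2+|Z|^2+2r\operatorname{Re}Z.$$

Substituting in (14) gives

$$a(1+a)=|Z|^2b(1+b),\qquad (2a+1)(2b+1)+\frac{\operatorname{Re}Z}{|Z|}=\frac{1+r^2}{2r}\cdot\frac{4a(1+a)}{|Z|}.$$

Here $e^{-C}=r$ and $2\sqrt{a(1+a)}=1/\sinh A$. So these identities imply

$$\cosh C=\cosh A\cosh B+\sinh A\sinh B\cos(\arg Z).$$

Thus the strict triangle inequalities hold, and (2) applies. Differentiating (2) gives

$$1-2\sigma_b=\frac{(1+r^2)(2a+1)-2r|Z|(2b+1)}{1-r^2}=1-2v,$$

$$1-2\sigma_a=\frac{(1+r^2)(2b+1)-2r(2a+1)/|Z|}{1-r^2}=1-2u.$$

Concavity finishes the proof. ∎

We seek a field $Z(x,y)$ for which $a\,dx+b\,dy$ and $v\,dx-u\,dy$ are closed. Put

$$\Theta_t=|1+tZ|\Big(dx+\frac{t}{|Z|}\,dy\Big).$$

By (14),

$$\begin{aligned}
\Theta_r+r^2\Theta_{1/r}&=(1-r^2)\big[(2a+1)\,dx+(2b+1)\,dy\big],\\
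\Theta_r-r^2\Theta_{1/r}&=(1-r^2)\big[(1-2v)\,dx-(1-2u)\,dy\big].
\end{aligned}$$

It therefore suffices to make $\Theta_t$ closed for every $t>0$.

### The field

Fix $\omega\in(0,1)$ and put $\chi=2\omega^2-1$. Use the coordinates $x=S(\xi)$, $y=S(\eta)$, and set

$$\Delta=(1-\xi^2)(1-\eta^2)-(\chi-\xi\eta)^2=1-\chi^2-\xi^2-\eta^2+2\chi\xi\eta .$$

The region $\Delta>0$ is the interior of an ellipse inscribed in $[-1,1]^2$. On it, define

$$Z=\frac{\chi-\xi\eta+\mathrm i\sqrt\Delta}{1-\xi^2},\qquad\text{so that}\qquad|Z|^2=\frac{1-\eta^2}{1-\xi^2}.$$

Then

$$(1-\xi^2)\,|1+tZ|^2=1+2t\chi+t^2-(\xi+t\eta)^2.\tag{15}$$

Consequently

$$\Theta_t=\frac2\pi\sqrt{1+2t\chi+t^2-(\xi+t\eta)^2}\;d(\xi+t\eta),$$

which is closed.

On the ellipse itself, $Z$ is real and equals the slope $d\eta/d\xi=(\chi\eta-\xi)/(\eta-\chi\xi)$. This follows from the identity

$$(\chi-\xi\eta)(\eta-\chi\xi)-(\chi\eta-\xi)(1-\xi^2)=\xi\Delta.$$

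In the $(x,y)$ plane the boundary curve therefore has slope $Z|Z|$. This is an increasing function of the slope of the ellipse. So the curve is strictly convex and tangent to the four sides of the unit square.

Extend $Z$ to each of the four corner regions as follows. From each point of the arc facing that corner, draw a tangent segment in the $(x,y)$ plane. Draw it to the vertical side if $|Z|\ge1$, and to the horizontal side if $|Z|\le1$. Keep $Z$ constant along the segment.

By strict convexity these segments do not cross. They fill the corner region except for the triangle cut off by the tangent of slope $\pm1$. On that triangle put $Z=\pm1$, with the same sign.

The resulting field is continuous away from the four points of contact with the sides. Where tangent segments are used and $1+tZ\neq0$,

$$d\Theta_t=\pm\,t\,dZ\wedge\Big(dx-\frac{dy}{Z|Z|}\Big)=0,$$

because $Z$ is constant along lines of slope $Z|Z|$. On the corner triangles, $\Theta_t$ has constant coefficients.

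A continuous form that is smooth and closed off finitely many smooth arcs has local primitives. So on $\Omega$, with its two contact points removed, there are $C^1$ functions $h$ and $g^*$ with

$$dh=a\,dx+b\,dy,\qquad dg^*=v\,dx-u\,dy,\qquad h(0,0)=0.$$

The function $g^*$ is Lipschitz, and $h$ is nondecreasing in each variable.

### Boundary values and optimality

On the antidiagonal we have $|Z|=1$, so $a=b$ and $h$ is constant. We compute this constant by integrating along the diagonal.

From the origin to $\xi=-\omega$ we have $Z=-1$ and $dh=0$. For $-\omega<\xi\le0$ we have $a=b$ and $2a+1=U/(1-r)$. By (15),

$$(1-\xi^2)\,U^2=(1-r)^2\big[1-\xi^2+\alpha(\omega^2-\xi^2)\big].$$

Integrating $2a\,dx$ shows that the constant is $p=p(\omega)$. Extend $h$ monotonically to the two contact points, and by $p$ above the antidiagonal. Then $h\in\mathcal H_p$.

Next, $h\,dg^*=0$ on the left side. Above the contact point we have $Z\ge1$, so $u=0$. Below it, $Z$ decreases from $-1$ to $-\infty$ as $y$ increases. While $Z\ge-1/r$ we have $b=0$, and hence $h=0$. After that, $u=0$. The bottom side is symmetric.

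Stokes' theorem now gives equality in (11) for the pair $h,g^*$. Small arcs around the contact points contribute nothing in the limit, since $h$ is bounded and $g^*$ is Lipschitz.

By Lemma 10 and (11), every $\tilde h\in\mathcal H_p$ satisfies

$$\iint_\Omega\big[\sigma(\nabla\tilde h,m)-\sigma(\nabla h,m)\big]\le\iint_\Omega(u,v)\cdot(\nabla\tilde h-\nabla h)\le0 .$$

Thus $h$ is a maximizer.

### The limit of the composition

On the antidiagonal we have $|Z|=1$ and $Z\ne-1$. So $a,b>0$ in a strip of $\Omega$ along it. By Lemma 4, $\sigma$ is differentiable at $\nabla h$ throughout this strip.

Corollary 8 now shows that every subsequential limit $g$ satisfies $\nabla g=\nabla g^*$ almost everywhere in the strip. Both functions are Lipschitz, so they differ by a constant there, including on the antidiagonal. By (13), almost surely,

$$\frac1n\#\{i\le xn:\ \mu_{n+1-i}>p(\omega)n\}\longrightarrow\int_0^x(u+v)(x',1-x')\,dx'.\tag{16}$$

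On the antidiagonal $\eta=-\xi$, and (14) gives $1-u-v=U/(1+r)$. If $\xi^2+\omega^2\ge1$, then $Z=1$ and $u+v=0$. Otherwise (15) gives

$$U^2=(1-r)^2+\frac{4r\omega^2}{1-\xi^2}.$$

In both cases $1-u-v$ equals the right side of (3). That expression is even in $\xi$, so reversing the indices in (16) has no effect.

The function $p(\omega)$ is continuous and strictly increasing, with $p(0)=0$. The right side of (16) tends to $0$ as $\omega\to1$. Hence (16) for rational $\omega$, together with the uniform first marginal, identifies the weak limit as the law of $(S(\xi),p(\zeta))$. ∎
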